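\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\divi}{div}

\newcommand{\mg}[1]{\mathcal{M}_{#1}}
\newcommand{\mgbar}[1]{\overline{\mathcal{M}}_{#1}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Zl}{\mathbb Z_{\ell}}
\newcommand{\Ql}{\mathbb Q_{\ell}}
\newcommand{\Cl}{\mathbb C_{\ell}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\LL}{\mathbb L}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
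\newtheorem*{theorem*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}

\title{The integral Chow ring of $\mg{1,n}$ for $n\geq 11$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that the codimension six Chow group of the moduli space of elliptic curves with at least
eleven marked points is infinite modulo every prime, over every algebraically closed field of
characteristic zero. We deduce that the integral Chow groups of $\mgbar{g,n}$ have infinite
$2$-torsion and $3$-torsion in all large degrees whenever $g\geq2$ and $g+n\geq12$.
\end{abstract}
\maketitle

\section{Introduction}

Integral Chow rings of moduli stacks of curves are computed one stratum at a time, and the answer is
a finite list of generators and relations. In genus one, Bishop computed $\CH(\mgbar{1,3})$
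\cite{Bis24} and showed that $\CH(\mg{1,n})$ is generated by $\lambda_1$ for $n\leq10$ \cite{Bis23},
while Battistella and Di Lorenzo treated compactifications with up to six marked points
\cite{BDL24, BDL25}. In higher genus the known rings include those of $\mgbar2$ \cite{Lar21} and
$\mg3$ \cite{Bis26}. How far can such finite descriptions go?

One obstruction is classical. The discriminant modular form gives a holomorphic form on
$\mgbar{1,11}$, so over $\mathbb C$ its group of zero-cycles is uncountable by the theorem of Mumford
and Roitman (see \cite[Section 3]{Lar26}). But on a smooth projective variety the zero-cycles of
degree zero form a divisible group. They vanish modulo every prime $\ell$, and in this example they
are expected to be torsion over $\Qbar$. One could therefore still hope for a finite answer over
$\Qbar$, or modulo $\ell$, or for the torsion. The last two are what the method of
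\textit{higher Chow groups with $\ell$-adic coefficients} \cite{Lar21, Bis24} is designed to see.

We show that none of these hopes is realized. The cycles responsible are supported on the fibers of
$\mg{1,n}\rightarrow\mg{1,1}$ over elliptic curves with complex multiplication.

\begin{theorem*}
Work over an algebraically closed field of characteristic zero, and let $\ell$ be any prime.
\begin{enumerate}
\item If $i=6$ or $i\geq8$, and $n\geq2i-1$, then $\CH^i(\mg{1,n})/\ell$ is infinite. In particular,
the ring $\CH(\mg{1,n})/\ell$ is finitely generated if and only if $n\leq10$.
\item The group $\CH^i(\mgbar{1,n})/\ell$ is infinite for $6\leq i\leq n-5$, and
$\CH^7(\mgbar{g,n})/\ell$ is infinite for $g\geq2$ and $n\geq10$.
\item Let $g\geq2$. Suppose that $\ell\in\{2,3\}$ and $g+n\geq12$, or that $\ell\leq2g-1$ and
$n\geq10$. Then for all sufficiently large $d$, the group $\CH^d(\mgbar{g,n})$ has infinitely many
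elements of order $\ell$.
\end{enumerate}
\end{theorem*}

For example, (3) applies to $\mgbar g$ for every $g\geq12$. The proof also shows that
$\CH^6(\mgbar{1,11})_{\QQ}$ is infinite-dimensional, a possibility raised in \cite{Pay26} on the basis
of Lilienfeldt's work on Kuga--Sato varieties of higher level \cite{Lil24}.

The proof of (1) has three steps. Hodge--Tate theory shows that a cycle which is divisible by every
power of $\ell$ has no Abel--Jacobi class in the cohomology coming from cusp forms. Over a finite
field, the Chebotarev density theorem shows that complex multiplication cycles have Abel--Jacobi
classes of unbounded order. Lifting these cycles to characteristic zero produces infinitely many
independent classes. Parts (2) and (3) follow by attaching tails. For (3) it matters that (1) holds
at $\ell=2$ and $3$, since these are the primes at which an elliptic tail has automorphisms.

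\subsection{Assumptions and notation}
Chow groups have integral coefficients, and those of quotient stacks are taken in the sense of
\cite{EG98}. Unless we say otherwise, they are taken over a fixed algebraically closed field $\Bbbk$ of
characteristic zero. We write $G_F$ for the absolute Galois group of a field $F$, and $\overline X$ for
the base change of a variety $X$ to the algebraic closure. Galois cohomology is continuous. For an
abelian group $A$ we put $A/\ell=A/\ell A$ and
$$
\widehat A_{\QQ}=\Big(\varprojlim_m A/\ell^mA\Big)\otimes_{\Zl}\Ql.
$$

\subsection{Attribution}
Detecting non-divisibility through Galois actions is due to Bloch and Esnault \cite{BE96}. Schoen
applied this to complex multiplication cycles on threefolds, giving the first infinite Chow groups
modulo $\ell$ over an algebraically closed field \cite{Sch86, Sch02}. Our strategy follows his, and
Proposition \ref{finite field} is a higher weight analogue of his work over finite fields \cite{Sch99}.
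Totaro reached all primes for very general abelian threefolds by working modulo every power of $\ell$
\cite{Tot16}, and we borrow that idea. Lemma \ref{Hodge Tate} is in the spirit of \cite{FKW24, CD23};
see \cite{Sca24} for an application of such results to Chow groups over $\Qbar$.

\section{Divisibility techniques}

In this section $X$ is a smooth, geometrically irreducible, quasi-projective variety over $\QQ$. We fix
$i\geq2$ and put $V=H^{2i-1}(\overline X,\Ql(i))$.

Let $Z\subset\overline X$ be closed of codimension at least $i$, and let $\Lambda$ be $\ZZ/\ell^m$,
$\Zl$, or $\Ql$. By purity there is an exact sequence
\begin{equation}\label{residue sequence}
0\rightarrow H^{2i-1}(\overline X,\Lambda(i))\rightarrow H^{2i-1}(\overline X\setminus Z,\Lambda(i))
\xrightarrow{\partial}\bigoplus\Lambda\rightarrow H^{2i}(\overline X,\Lambda(i)),
\end{equation}
where the sum is over the components of $Z$ of codimension $i$ and the last map is the cycle class.

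\begin{definition}
Let $L$ be a number field, and let $z$ be a codimension $i$ cycle on $X_L$ with coefficients in $\Zl$
whose class in $H^{2i}(\overline X,\Ql(i))$ vanishes. Take $Z$ to be its support and $\Lambda=\Ql$, and
choose $e$ with $\partial e=z$. The \textit{Abel--Jacobi class} $\AJ(z)\in H^1(L,V)$ is the class of
the cocycle $\sigma\mapsto\sigma e-e$.
\end{definition}

This construction is $\Zl$-linear. It commutes with smooth pullback and finite \'etale pushforward.

\begin{definition}
A class in $H^d(U,\Zl(i))$, for $U$ a dense open subset of $\overline X$, is \textit{negligible} if for
every $m$ its reduction modulo $\ell^m$ vanishes on some dense open subset, which may depend on $m$.
We denote by $N\subseteq V$ the span of the negligible classes.
\end{definition}

The negligible classes on $\overline X$ form a Galois-stable $\Zl$-module, so $N$ is a
subrepresentation of $V$.

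\begin{lemma}[After Bloch--Esnault \cite{BE96}]\label{divisible cycles}
If $z$ vanishes in $\CH^i(\overline X)/\ell^m$ for every $m$, then $\AJ(z)$ maps to zero in
$H^1(L,V/N)$.
\end{lemma}

\begin{proof}
After multiplying $z$ by a power of $\ell$, we may choose
$e\in H^{2i-1}(\overline X\setminus Z,\Zl(i))$ with $\partial e=z$. Let $A_m$ be the set of
$b\in H^{2i-1}(\overline X,\ZZ/\ell^m(i))$ such that $e-b$ vanishes modulo $\ell^m$ on a dense open
subset. We claim that $A_m$ is nonempty.

By assumption $z\equiv\sum_j\divi(f_j)$ modulo $\ell^m$, where the $f_j$ are rational functions on
distinct subvarieties $W_j$ of codimension $i-1$. Put $W=\bigcup W_j$. Choose a closed set
$Z'\supseteq Z$ of codimension at least $i$ such that $W\setminus Z'$ is smooth and the $f_j$ are units
on it. The Gysin image of their Kummer classes is, up to sign, a class
$$
e'\in H^{2i-1}(\overline X\setminus Z',\ZZ/\ell^m(i))\quad\text{with}\quad\partial e'=z.
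$$
By \eqref{residue sequence}, $e-e'$ extends to a class $b$ on $\overline X$. The class $e-b=e'$ vanishes
away from $W$, and $W\neq\overline X$ because $i\geq2$. Hence $b\in A_m$.

The $A_m$ form an inverse system of nonempty finite sets. So there is
$b\in H^{2i-1}(\overline X,\Zl(i))$ such that $e-b$ is negligible. The cocycle
$\sigma\mapsto\sigma(e-b)-(e-b)$ represents $\AJ(z)$ and takes values in $N$.
\end{proof}

The next lemma bounds $N$. It makes no assumption about reduction at $\ell$, which is why our results
hold at every prime.

\begin{lemma}\label{Hodge Tate}
Suppose that $X$ is projective, and let $N'\subseteq H^d(\overline X,\Ql)$ be the span of the negligible
classes. Then $\Cl(-d)$ does not occur in the Hodge--Tate decomposition of $N'\otimes\Cl$.
\end{lemma}

\begin{proof}
The Hodge--Tate spectral sequence \cite[Theorem 3.20]{Scho13}
$$
H^a(X,\Omega^b)\otimes\Cl(-b)\implies H^{a+b}(\overline X,\Ql)\otimes\Cl
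$$
is the Leray spectral sequence of the completed structure sheaf $\widehat{\mathcal O}$, for the map
from the pro-\'etale site of the rigid space $X_{\Cl}^{\mathrm{an}}$ to its \'etale site. It is Galois
equivariant. The kernel of its edge map
$$
\mathrm{HT}:H^d(\overline X,\Ql)\otimes\Cl\rightarrow H^0(X,\Omega^d)\otimes\Cl(-d)
$$
involves only the twists $\Cl(-b)$ with $b<d$. It therefore suffices to show that
$\mathrm{HT}(\alpha)=0$ for every negligible $\alpha\in H^d(\overline X,\Zl)$.

Let $U$ be a dense affine open subset of $X_{\Cl}$. As $U$ is smooth, $U^{\mathrm{an}}$ contains a
polydisc as an open subspace. Hence it contains the generic fiber $\mathfrak U_\eta$ of a formal torus
$$
\mathfrak U=\Spf R,\qquad R=\mathcal O_{\Cl}\langle T_1^{\pm1},\dots,T_{\dim X}^{\pm1}\rangle.
$$
Let $\nu$ be the map from the pro-\'etale site of $\mathfrak U_\eta$ to the Zariski site of
$\mathfrak U$. By \cite[Theorem 8.3 and Lemma 6.4]{BMS18}, the quotient $\mathcal F$ of
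$R^d\nu_*\widehat{\mathcal O}^+$ by its $(\zeta_\ell-1)$-torsion is a twist of
$\Omega^d_{\mathfrak U}$, and so it is a free $\mathcal O_{\mathfrak U}$-module of finite rank. The
class $\alpha$ defines a section $s$ of $\mathcal F$.

Fix $m$. There is a nonzero function $f$ on $U$ such that $\alpha$ vanishes modulo $\ell^m$ where
$f\neq0$. The restriction of $f$ to $\mathfrak U_\eta$ is nonzero, and we scale $f$ so that it has Gauss
norm one. The generic fiber of $\mathfrak U'=\Spf R\langle1/f\rangle$ lies in the locus $f\neq0$, so
$\alpha$ is divisible by $\ell^m$ in its pro-\'etale cohomology. Thus $s$ vanishes modulo $\ell^m$ on
$\mathfrak U'$. Since the Gauss norm is multiplicative, $R/\ell^m\rightarrow(R/\ell^m)[1/f]$ is
injective, and $s$ vanishes modulo $\ell^m$ on $\mathfrak U$.

This holds for all $m$, so $s=0$. Inverting $\ell$, we find that the form $\mathrm{HT}(\alpha)$ vanishes
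on $\mathfrak U_\eta$. It therefore vanishes identically.
\end{proof}

\begin{lemma}\label{base change}
Let $\mathcal X$ be a quotient stack of finite type over $\Qbar$, and put $A=\CH^d(\mathcal X)$.
\begin{enumerate}
\item If $\widehat A_{\QQ}$ is infinite-dimensional over $\Ql$, then $A/\ell$ is infinite.
\item The map $A/\ell\rightarrow\CH^d(\mathcal X_{\Bbbk})/\ell$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Finitely many elements which generate $A/\ell$ also generate every $A/\ell^m$, and so they generate
the inverse limit over $\Zl$. This gives (1). For (2), a relation over $\Bbbk$ spreads out over a smooth
$\Qbar$-variety, and we specialize it to a $\Qbar$-point.
\end{proof}

\section{Defining the cycles}

Fix an integer $i$ such that there is a nonzero cusp form of weight $2i$ for $\SL_2(\ZZ)$. This means
that $i=6$ or $i\geq8$. Put $r=i-1$, fix $n\geq2r+1$, and let $X$ be $\mg{1,n}$ over $\QQ$. Since
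$n\geq5$, this is a smooth quasi-projective variety. We keep the notation $V$ and $N$ from the previous
section.

Let $\mathbb T$ be the $\ell$-adic Tate module of the universal elliptic curve, and let $\mathbb H$ be
its first cohomology with coefficients in $\Zl$. These are lisse sheaves on $\mg{1,1}$ over
$\ZZ[1/\ell]$. For an endomorphism $\theta$ of an elliptic curve $E$, with graph $\Gamma_\theta$, put
$$
D_\theta=\Gamma_\theta-E\times0-\deg(\theta)(0\times E).
$$
Poincar\'e duality gives an isomorphism $\End(\mathbb T)\cong\mathbb H\otimes\mathbb H(1)$, which we
normalize so that $\theta$ corresponds to the class of $D_\theta$. The endomorphisms of trace zero
correspond to the symmetric tensors.

\begin{definition}
Let $\LL\subset\mathbb H^{\otimes2r}(r)$ be the sheaf of symmetric tensors. For an element $\theta$ of
trace zero in a stalk of $\End(\mathbb T)$, put
$$
v(\theta)=\sum_{\tau\in\mathfrak S_{2r}}\tau(\theta^{\otimes r})\in\LL.
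$$
\end{definition}

If we view $\theta$ as a binary quadratic form and $\LL\otimes\Ql$ as the space of binary forms of
degree $2r$, then $v(\theta)$ is a fixed nonzero multiple of $\theta^r$.

It is convenient to have a base which is a scheme. Let $Y=Y_1(5)$ over $\ZZ[1/5\ell]$, with universal
curve $E\rightarrow Y$. It is finite \'etale over $\mg{1,1}$, and it is the complement of an \'etale
divisor in a smooth proper curve with geometrically connected fibers. By Abhyankar's lemma, $\mathbb T$
is tame along this divisor. So in every characteristic its geometric monodromy group is the same open
subgroup $G\subseteq\SL_2(\Zl)$, and the groups
$$
P=H^1_c(\overline Y,\LL(1))\quad\text{and}\quad H^2_c(\overline Y,\LL(1))=\LL_G
$$
are unchanged by specialization. The group of coinvariants $\LL_G$ is finite. Call its order $c_0$.

\begin{definition}\label{CM pair}
Let $F$ be a number field, or a finite field of characteristic prime to $5\ell$. A \textit{CM pair} over
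$F$ is a pair $x=(t,\theta)$, where $t\in Y(F)$ and $\theta$ is a nonzero endomorphism of $E_t$ over $F$
of trace zero. With $j:Y\setminus t\rightarrow Y$ the inclusion, there is an exact sequence of
$G_F$-modules
\begin{equation}\label{extension}
0\rightarrow P\rightarrow H^1_c(\overline Y,Rj_*\LL(1))\rightarrow\LL_t\rightarrow\LL_G.
\end{equation}
The element $c_0v(\theta)\in\LL_t$ is Galois invariant and maps to zero in $\LL_G$. We define
$a(x)\in H^1(F,P)$ to be its image under the connecting homomorphism.
\end{definition}

Now let $A\rightarrow Y_{\QQ}$ be the $2r$-th fiber power of $E$, and put
$X_Y=X\times_{\mg{1,1}}Y_{\QQ}$. Taking the first marked point as the origin and recording the next $2r$
marked points gives a diagram
$$
A\xleftarrow{\ \rho\ }X_Y\xrightarrow{\ \pi\ }X,
$$
with $\rho$ smooth and $\pi$ finite \'etale.

\begin{definition}
For a CM pair $x=(t,\theta)$ over a number field, put
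$$
w(x)=\sum_{\tau\in\mathfrak S_{2r}}\sgn(\tau)\,\tau_*(D_\theta\times\dots\times D_\theta).
$$
This is a cycle of codimension $r$ on $A_t=E_t^{2r}$, and so of codimension $i$ on $A$. The
\textit{CM cycle} attached to $x$ is $z(x)=c_0\,\pi_*\rho^*w(x)$.
\end{definition}

A permutation of the factors of $E_t^{2r}$ acts on $H^1(E_t)^{\otimes2r}$ by its sign times the
permutation of tensors. Hence the class of $w(x)$ in the cohomology of $A_t$ is $v(\theta)$.

\begin{definition}
Let $S$ be the image of the map
$$
H^1_c(\mg{1,1,\Qbar},\LL(1)\otimes\Ql)\rightarrow H^1(\mg{1,1,\Qbar},\LL(1)\otimes\Ql).
$$
The trace along $Y\rightarrow\mg{1,1}$ gives a surjection $P\otimes\Ql\rightarrow S$. Let $T\subset S$ be
the lattice which is the image of $P$. We also write $a(x)$ for the image of $a(x)$ in $H^1(F,T)$ or
$H^1(F,S)$.
\end{definition}

We recall the facts about modular forms that we need.

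\begin{theorem}[Deligne \cite{Del71, Del74}, Faltings \cite{Fal87}, Ribet \cite{Rib75}]\label{modular}
The representation $S(-i)\otimes\overline{\QQ}_\ell$ is a direct sum of two-dimensional representations
$V_f$ of $G_{\QQ}$, one for each normalized cuspidal eigenform $f$ of level one and weight $2i$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item at every prime $p\neq\ell$, the representation $S$ is unramified and pure of weight $-1$;
\item both $\Cl$ and $\Cl(1-2i)$ occur in the Hodge--Tate decomposition of $V_f$;
\item the Zariski closure of the image of $G_{\QQ}$ on $V_f$ contains $\SL_2$.
\end{enumerate}
\end{theorem}

The derived pushforward of $\Ql$ along the universal elliptic curve splits as the sum of its cohomology
sheaves. By the K\"unneth formula the same holds for its fiber powers, so $H^1(\LL(1)\otimes\Ql)$ is a
summand of $H^{2i-1}(\Ql(i))$ of the $2r$-th fiber power. Pulling back to $X$ gives a Galois equivariant
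map $\varphi:S\rightarrow V$.

\begin{proposition}\label{cycle properties}
The map $\varphi$ has the following properties.
\begin{enumerate}
\item For every CM pair $x$ over a number field, the class of $z(x)$ in $H^{2i}(\overline X,\Ql(i))$
vanishes, and $\AJ(z(x))=\varphi(a(x))$.
\item The composite $S\rightarrow V\rightarrow V/N$ is injective.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (1)]
Under the splitting above, the Gysin maps from the cohomology of $\overline A_t$ to that of $\overline A$
factor through the groups $H^2(\overline Y,-)$. These vanish because $Y$ is affine. So $w(x)$ is
homologically trivial on $\overline A$, and there is an exact sequence
$$
0\rightarrow H^{2i-1}(\overline A,\Ql(i))\rightarrow H^{2i-1}(\overline A\setminus\overline A_t,\Ql(i))
\rightarrow H^{2r}(\overline A_t,\Ql(r))\rightarrow0.
$$
The first three terms of \eqref{extension} map to this sequence. A class $e$ with $\partial e=c_0w(x)$
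restricts to an element of the middle group which lifts $c_0v(\theta)$. Therefore $\AJ(c_0w(x))$ is the
image of $a(x)$. Now apply $\pi_*\rho^*$, and use that the trace along $Y\rightarrow\mg{1,1}$ commutes
with base change.
\end{proof}

\begin{proof}[Proof of (2)]
Let $X'$ be a smooth projective compactification of $X$ over $\QQ$. By the Eichler--Shimura isomorphism,
the complex Betti realization of $S$ is spanned by the classes of cusp forms and their conjugates. The map
$\varphi$ sends the class of a cusp form $f$ to a nonzero multiple of the class of
$$
f(\tau)\,d\tau\wedge dz_1\wedge\dots\wedge dz_{2r}.
$$
This form is holomorphic on $\mgbar{1,n}$ (see \cite[Section 2]{CLP23}), and hence on $X'$. The sum
$H^{2i-1,0}(X')\oplus H^{0,2i-1}(X')$ injects into the cohomology of every dense Zariski open subset. It
follows that $\varphi$ is injective, and that its image lies in the image of
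$H^{2i-1}(\overline X{}',\Ql(i))$.

Put $S_0=\varphi^{-1}(N)$. If a class on $\overline X{}'$ restricts to an element of $N$, then a nonzero
multiple of it is negligible. Thus $S_0(-i)$ is a subquotient of the representation $N'$ of
Lemma \ref{Hodge Tate}, applied to $X'$ with $d=2i-1$. So $\Cl(1-2i)$ does not occur in the Hodge--Tate
decomposition of $S_0(-i)$. On the other hand, $S_0(-i)\otimes\overline{\QQ}_\ell$ is a sum of
representations $V_f$, since these are irreducible. By Theorem \ref{modular}(b), $S_0=0$.
\end{proof}

\section{Computing modulo $\ell$}

Fix a prime $p\nmid5\ell$ and a place of $\Qbar$ above it, with residue field $\Fbar$. Specialization
makes $P$, $T$, and $S$ into modules over the Galois group of $\mathbb F_p$. By
Theorem \ref{modular}(a), no eigenvalue of Frobenius on $S$ is a root of unity. So for every finite field
$F\subset\Fbar$ we have
$$
H^1(F,T)=(S/T)^{G_F}.
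$$
In this way each CM pair $x$ over a finite subfield of $\Fbar$ gives an element $a(x)\in S/T$.

\begin{proposition}\label{finite field}
The elements $a(x)\in S/T$ have unbounded order.
\end{proposition}

\begin{proof}
Let $B\subseteq S/T$ be the subgroup that they generate, and fix a finite field $F\subset\Fbar$. For a
closed point $t$ of $Y_F$, let $\phi_t$ be the Frobenius endomorphism of $E_t$ over the residue field of
$t$, and put $\theta_t=2\phi_t-\tr\phi_t$. Let
$$
\gamma_t\in H^2_c(Y_F,\LL(1))
$$
be the Gysin image of $v(\theta_t)\in H^0(t,\LL)$. The Hochschild--Serre spectral sequence gives
$$
0\rightarrow H^1(F,P)\rightarrow H^2_c(Y_F,\LL(1))\rightarrow\LL_G,
$$
so $c_0\gamma_t\in H^1(F,P)$. It is zero if $\theta_t=0$. Otherwise it is, up to sign, the corestriction of
$a(t,\theta_t)$, by the usual comparison of this spectral sequence with extension classes
\cite[Section 9]{Jan90}. In $S/T$, corestriction is the sum over Galois conjugates. So in both cases
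$c_0\gamma_t$ maps into $B$.

We claim that the quotient of $H^2_c(Y_F,\LL(1))$ by the $\Zl$-span of the $\gamma_t$ is killed by an
integer $c>0$ which does not depend on $F$. Put $\mathbb D=\Hom(\LL,\Ql/\Zl)$. By Poincar\'e duality over
$F$, the Pontryagin dual of $H^2_c(Y_F,\LL(1))$ is $H^1(\pi_1(Y_F),\mathbb D)$. We must therefore bound the
order of the class of a cocycle $\eta:\pi_1(Y_F)\rightarrow\mathbb D$ which pairs to zero with every
$\gamma_t$.

For $g\in\pi_1(Y_F)$, acting on $\mathbb T$, put $v_g=v(2g-\tr g)$. This vector depends continuously on
$g$, is fixed by $g$, and satisfies $v_{hgh^{-1}}=hv_g$. It follows that
$$
\Psi(g)=\langle\eta(g),v_g\rangle\in\Ql/\Zl
$$
is a locally constant class function. An arithmetic Frobenius element at $t$ acts on $\mathbb T$ as
$\phi_t$, so the value of $\Psi$ on it is, up to sign, the pairing of $\eta$ with $\gamma_t$. This is zero.
By the Chebotarev density theorem, $\Psi$ vanishes identically.

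Suppose that $h\in\pi_1(\overline Y)$ acts trivially on $\mathbb T$. Then $v_{hg}=v_g$ and
$\eta(hg)=\eta(h)+\eta(g)$, and so
$$
\langle\eta(h),v_g\rangle=\Psi(hg)-\Psi(g)=0
$$
for all $g$. As $g$ runs over $G$, the elements $2g-\tr g$ are Zariski dense among the endomorphisms of
trace zero, and the $r$-th powers of binary quadratic forms span the forms of degree $2r$. So the $v_g$
with $g\in G$ span a sublattice of $\LL$ of some finite index $c_1$, and $c_1\eta(h)=0$. Hence the
restriction of $c_1\eta$ to $\pi_1(\overline Y)$ is inflated from $H^1(G,\mathbb D)$.

This last group is finite, say of order $c_2$. Indeed, by Lazard's theory \cite{Laz65} the cohomology
groups of $G$ with coefficients in $\LL$ are finitely generated, and rationally they embed in the
cohomology of $\mathfrak{sl}_2$ with coefficients in a nontrivial irreducible representation, which
vanishes. Finally, the kernel of restriction to $\pi_1(\overline Y)$ is $H^1(F,\mathbb D^G)$, which is
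killed by $c_0$. This proves the claim, with $c=c_0c_1c_2$.

The map $H^1(F,P)\rightarrow H^1(F,T)$ is surjective, as both groups are Frobenius coinvariants. The claim
therefore shows that $B$ contains $c_0c\,(S/T)^{G_F}$ for every $F$. So $B$ contains $c_0c\,(S/T)=S/T$.
Since $S\neq0$, this group cannot be generated by elements of bounded order.
\end{proof}

We now return to characteristic zero. Let $\Omega\subset\Qbar$ be the compositum of all abelian extensions
of all imaginary quadratic fields. By the theory of complex multiplication, every CM pair over a number
field descends to a subfield of $\Omega$.

\begin{lemma}\label{descent}
For each number field $K$ there is an integer $c_3>0$ with the following property. Let $L\subset K\Omega$
be a finite Galois extension of $K$, and let $a\in H^1(L,T)$ be a class whose image in $H^1(L,S)$ comes
from $H^1(K,S)$. Then $c_3a$ comes from $H^1(K,T)$.
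\end{lemma}

\begin{proof}
The second derived subgroup of $G_K$ acts trivially on $K\Omega$. By Theorem \ref{modular}(c), the Zariski
closure of its image on each $V_f$ still contains $\SL_2$. Hence $S$ has no nonzero
$G_{K\Omega}$-invariants, and so $(S/T)^{G_{K\Omega}}$ is finite. Let $c_3$ be its order.

The kernel of $H^1(L,T)\rightarrow H^1(L,S)$ is $(S/T)^{G_L}$, which is killed by $c_3$. Therefore $c_3a$
is invariant under $\Gal(L/K)$. Since $T^{G_L}=0$, the inflation--restriction sequence identifies the
invariant classes with $H^1(K,T)$.
\end{proof}

\begin{proposition}\label{infinite rank}
Put $C=\CH^i(\overline X)$. The CM cycles span an infinite-dimensional $\Ql$-subspace of
$\widehat C_{\QQ}$.
\end{proposition}

\begin{proof}
Suppose that their span has finite dimension $s$. Let $x_1,\dots,x_k$ be CM pairs over a number field $L$.
The kernel of the map $\Zl^k\rightarrow\varprojlim C/\ell^m$ given by the $z(x_j)$ has rank at least $k-s$.
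By Lemma \ref{divisible cycles} and Proposition \ref{cycle properties}(1), the classes $\varphi(a(x_j))$
then span a subspace of dimension at most $s$ in $H^1(L,V/N)$. By Proposition \ref{cycle properties}(2),
the kernel of
$$
H^1(L,S)\rightarrow H^1(L,V/N)
$$
is a quotient of the invariants of $V/(N+\varphi(S))$, so it has dimension at most $\dim V$. Thus the
$a(x_j)$ span a subspace of dimension at most $s+\dim V$ in $H^1(L,S)$.

This bound does not depend on $L$ or on the $x_j$, and restriction to a finite extension is injective on
$H^1(-,S)$. So there is a single number field $K$ such that, for every CM pair $x$ over a number field
$L\supseteq K$, the class $a(x)\in H^1(L,S)$ comes from $H^1(K,S)$. Let $c_3$ be the integer attached to $K$
by Lemma \ref{descent}.

Let $K'$ be the completion of $K$ at our place above $p$. By Theorem \ref{modular}(a), neither $S$ nor
$S^\vee(1)$ has nonzero $G_{K'}$-invariants. Since $p\neq\ell$, local duality and the local Euler
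characteristic formula give $H^1(K',S)=0$. Hence $H^1(K',T)$ is finite, say of order $c_4$.

Let $x_0$ be any CM pair over a finite subfield of $\Fbar$. Deuring's lifting theorem says that an elliptic
curve over $\Fbar$ together with an endomorphism is the good reduction of such a pair over $\Qbar$
\cite[Chapter 13, Section 5]{Lan87}. The point of order five lifts as well. So $x_0$ is the reduction of a
CM pair $x=(t,\theta)$, which we may take to be defined over a finite Galois extension $L\subset K\Omega$
of $K$. Let $L'$ be the completion of $L$, and let $F$ be its residue field.

The point $t$ extends to a section of $Y$ over the ring of integers of $L'$. By tameness, the sequence
\eqref{extension} for $x$ is then unramified over $L'$ and specializes to the sequence for $x_0$. Therefore
the image of $a(x)$ in $H^1(L',T)$ is the inflation of $a(x_0)\in H^1(F,T)$. But $c_3a(x)$ comes from
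$H^1(K,T)$, so its image in $H^1(L',T)$ is killed by $c_4$. Inflation is injective, and we conclude that
$$
c_3c_4\,a(x_0)=0
$$
for every $x_0$. This contradicts Proposition \ref{finite field}.
\end{proof}

To pass to higher genus we need the self-intersection of a boundary divisor. From now on $i$ and $n$ are
no longer fixed. Let $g,h\geq1$ and $n\geq0$, and assume that $n>0$ or $g>h$. Consider the gluing map
$$
\xi:\mgbar{h,1}\times\mgbar{g,n+1}\rightarrow\mgbar{g+h,n},
$$
and let $\psi$ and $\psi'$ be the cotangent classes at the two glued points. Put
$\mathcal D=\mgbar{h,1}\times\mgbar{h,1}\times\mgbar{g-h,n+2}$, understood to be empty if $g<h$. There are
two maps $\beta_1,\beta_2:\mathcal D\rightarrow\mgbar{h,1}\times\mgbar{g,n+1}$, given by
$$
\beta_1(C_1,C_2,C)=(C_1,C_2\cup C),\qquad\beta_2(C_1,C_2,C)=(C_2,C_1\cup C).
$$

\begin{lemma}\label{self intersection}
For every $y\in\CH(\mgbar{h,1}\times\mgbar{g,n+1})$ we have
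$$
\xi^*\xi_*y=-(\psi+\psi')\,y+\beta_{1*}\beta_2^*y.
$$
\end{lemma}

\begin{proof}
The map $\xi$ is finite, representable, and unramified, and its normal bundle has first Chern class
$-\psi-\psi'$. The fiber product of $\xi$ with itself parametrizes stable curves with two chosen
\textit{tails}, by which we mean unmarked connected subcurves of genus $h$ meeting the rest of the curve in
one node. By stability, one tail cannot properly contain another. Two tails cannot cover the curve, because
$n>0$ or $g>h$. So they are equal or disjoint, and the fiber product is the disjoint union of the diagonal
and $\mathcal D$. The second piece has the expected dimension. The claim now follows from the excess
intersection formula, as in \cite[Appendix A]{GP03}. It holds integrally because all the maps involved are
representable.
\end{proof}

\begin{proposition}\label{tails}
With $g,h,n$ as above, suppose that some $(C_0,q)\in\mgbar{h,1}$ has an automorphism of order $\ell$ which
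acts nontrivially on the tangent line at $q$. Suppose also that $\CH^i(\mgbar{g,n+1})/\ell$ is infinite.
Then for every $j\geq\max(i,3h-1)$, the group $\CH^{i+j+1}(\mgbar{g+h,n})$ is infinite modulo $\ell$ and has
infinitely many elements of order $\ell$.
\end{proposition}

\begin{proof}
Define $\Phi:\CH^i(\mgbar{g,n+1})\rightarrow\CH^{i+j+1}(\mgbar{g+h,n})$ by
$$
\Phi(z)=\xi_*(\psi^j\times z).
$$
As $j>\dim\mgbar{h,1}=3h-2$, the class $\psi^j$ is torsion. So the image of $\Phi$ has finite exponent.

The automorphism gives a map $B\mu_\ell\rightarrow\mgbar{h,1}$. The pullback $u$ of $\psi$ is the first
Chern class of a faithful character. For every smooth quotient stack $\mathcal X$ we then have
$$
\CH(B\mu_\ell\times\mathcal X)=\CH(\mathcal X)[u]/(\ell u),
$$
since $B\mu_\ell$ is the complement of the zero section in the $\ell$-th power of the universal line bundle
on $B\mathbb G_m$.

Pull $\Phi(z)$ back to $B\mu_\ell\times\mgbar{g,n+1}$ and apply Lemma \ref{self intersection}. The first
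term becomes $-(u+\psi')u^jz$. In the second term, $\psi^j$ is pulled back from the factor parametrizing
$C_2$, so it does not involve $u$. The pullback of $z$ has degree at most $i$ in $u$, and pushing forward is
linear over $\ZZ[u]$. So the second term has degree at most $i\leq j$ in $u$. It follows that the
coefficient of $u^{j+1}$ is
$$
-z\in\CH^i(\mgbar{g,n+1})/\ell.
$$
Hence $\Phi$ is injective modulo $\ell$, which proves the first claim. It also shows that the
$\ell$-primary part of the image of $\Phi$ is infinite. An infinite abelian $\ell$-group of finite exponent
has infinitely many elements of order $\ell$.
\end{proof}

\begin{theorem}\label{main theorem}
Let $\ell$ be any prime.
\begin{enumerate}
\item If $i=6$ or $i\geq8$, and $n\geq2i-1$, then $\CH^i(\mg{1,n})/\ell$ is infinite. In particular,
the ring $\CH(\mg{1,n})/\ell$ is finitely generated if and only if $n\leq10$.
\item The group $\CH^i(\mgbar{1,n})/\ell$ is infinite for $6\leq i\leq n-5$, and
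$\CH^7(\mgbar{g,n})/\ell$ is infinite for $g\geq2$ and $n\geq10$.
\item Let $g\geq2$. Suppose that $\ell\in\{2,3\}$ and $g+n\geq12$, or that $\ell\leq2g-1$ and
$n\geq10$. Then for all sufficiently large $d$, the group $\CH^d(\mgbar{g,n})$ has infinitely many
elements of order $\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (1)]
The first statement follows from Proposition \ref{infinite rank} and Lemma \ref{base change}. Taking $i=6$
shows that the ring is not finitely generated for $n\geq11$. For $n\leq10$ it is generated by $\lambda_1$
\cite{Bis23}.
\end{proof}

\begin{proof}[Proof of (2)]
Restriction to $\mg{1,11}$ is surjective, so $\CH^6(\mgbar{1,11})/\ell$ is infinite. The universal curve
$f:\mgbar{1,n+1}\rightarrow\mgbar{1,n}$ has a section $\sigma$, and $\sigma^*f^*=f_*\sigma_*=\id$. Thus
$\CH^i(\mgbar{1,n})$ is a direct summand of both $\CH^i(\mgbar{1,n+1})$ and $\CH^{i+1}(\mgbar{1,n+1})$. The
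statement in genus one follows by induction on $n$.

Now let $g\geq2$ and $n\geq10$. By Lemma \ref{base change} we may work over $\Qbar$. Choose a smooth
projective curve $\Sigma\rightarrow\mgbar{g-1,1}$ on which $\psi$ has degree $e\neq0$. A pencil of plane
cubics works if $g=2$, and a fixed curve with a moving point works otherwise. Consider the maps
$$
\CH^6(\mgbar{1,n+1})\rightarrow\CH^7(\mgbar{g,n})\rightarrow\CH^6(\mg{1,n+1}).
$$
The first is $z\mapsto\xi_*(1\times z)$. The second is pullback to $\Sigma\times\mg{1,n+1}$ followed by
pushforward. The last term in Lemma \ref{self intersection} is supported over the boundary of
$\mgbar{1,n+1}$, so the composite is $-e$ times the restriction map. It therefore becomes surjective after
completing and tensoring with $\Ql$. By Proposition \ref{infinite rank} and Lemma \ref{base change}(1),
$\CH^7(\mgbar{g,n})/\ell$ is infinite.
\end{proof}

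\begin{proof}[Proof of (3)]
For $\ell=2$ and $3$ there is an elliptic curve with an automorphism of order $\ell$, so
Proposition \ref{tails} applies with $h=1$. If $g+n\geq12$, then $\CH^6(\mgbar{1,g+n-1})/\ell$ is infinite
by (2). We apply the proposition $g-1$ times, each time trading a marked point for an elliptic tail. If a
step uses the last marked point, then it starts from genus at least $11$, so the standing assumption of
Lemma \ref{self intersection} always holds.

For the second case we may assume that $\ell$ is odd, since $g+n\geq12$. The curve $y^2=x^\ell+1$ has genus
$(\ell-1)/2\leq g-1$. Mark its point at infinity. The automorphism $x\mapsto\zeta_\ell x$ acts nontrivially
on the local parameter $x^{(\ell-1)/2}/y$ there, and it fixes $(0,1)$. If the genus is less than $g-1$, attach
at $(0,1)$ a curve with the trivial action to make up the difference. Now apply Proposition \ref{tails} to
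$\CH^6(\mgbar{1,n+1})$ with $h=g-1$.
\end{proof}

\begin{note}
Algebraically trivial cycles are divisible, so they vanish in the $\ell$-adic completion. Proposition
\ref{infinite rank} therefore shows that $\CH^6(\mgbar{1,n})$ has infinite rank modulo algebraic equivalence
for all $n\geq11$, already over $\Qbar$.
\end{note}

\begin{note}
The higher Chow group $\CH^d(\mathcal X,1;\ZZ/\ell)$ surjects onto the $\ell$-torsion of $\CH^d(\mathcal X)$,
so it is infinite in the cases of Theorem \ref{main theorem}(3). By excision, every finite stratification of
one of these stacks has a stratum with an infinite first higher Chow group modulo $\ell$ in some degree. Thus
no choice of stratification restores the finiteness used in \cite{Lar21, Bis24}.
\end{note}

\begin{note}
The bound $n\geq11$ is sharp for $\mg{1,n}$. We do not claim that the bound $g+n\geq12$ is sharp in higher
genus.
\end{note}

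\end{document}
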